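\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\II}{\mathrm{II}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Heat traces of projective varieties]{The heat trace of a singular projective variety}
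\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective variety of dimension $n$ with arbitrary singularities, and let $\Delta$ be the Laplacian of the Fubini--Study metric on its regular part. We prove that $\Tr e^{-t\Delta}=a_0t^{-n}+a_1t^{1-n}+O(t^{1-n+\delta})$ for some $\delta>0$, and we compute $a_0$ and $a_1$. For $n\ge2$ we show that nothing more of the classical expansion survives in general: there are normal varieties whose heat trace contains a term $t^{1-n+1/q}/\log t$, with $q$ arbitrarily large. Their spectral zeta functions have no meromorphic continuation to the plane. This settles in the negative the problem of the existence of a full heat trace expansion on algebraic varieties. It also shows that their heat kernels cannot in general be made polyhomogeneous by blow-ups, although every variety is conformal to a manifold with a Lie structure at infinity.
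\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

Let $X\subset\PP^N$ be an irreducible complex projective variety of dimension $n\geq 1$, and let $X_0$ be its regular part. We give $X_0$ the metric $g$ induced by the Fubini--Study metric of holomorphic sectional curvature $4$. The Friedrichs extension $\Delta$ of the Laplacian on functions has discrete spectrum, and $e^{-t\Delta}$ is of trace class \cite{LT}. A basic question is whether there is an expansion
\begin{equation}\label{eq.classical}
  \Tr e^{-t\Delta}\ \sim\ \sum_{\alpha,k}a_{\alpha k}\,t^\alpha(\log t)^k,\qquad t\to0,
\end{equation}
with $\alpha\in\CC$, with integers $k\ge0$, and with finitely many terms in each half-plane $\Re\alpha\le R$. We call such an expansion \emph{classical}. It is what provides the meromorphic continuation of the zeta function $\zeta(s)=\sum_{\lambda_j>0}\lambda_j^{-s}$, and hence the usual definition of the determinant of $\Delta$.

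Melrose \cite{meicm} proposed a general approach to questions of this kind. One resolves the space to a manifold with corners carrying a Lie algebra of vector fields $\VV$, associates to $\VV$ a pseudodifferential calculus, and then seeks the relevant kernels as polyhomogeneous distributions on blown-up spaces. Ammann, Lauter, and Nistor \cite{ALN} constructed the calculus for every Lie structure at infinity. Their construction applies to a conformal multiple of $g$ on any variety (Proposition \ref{prop.Lie}). What remains is the last step, which for the heat kernel would give \eqref{eq.classical}.

Classical expansions are known for conical singularities, by the work of Cheeger \cite{Cheeger}, and more generally for iterated wedge metrics \cite{AG}. Br\"uning and Lesch \cite{BL} proved \eqref{eq.classical} for all algebraic curves. In higher dimensions the induced metric is usually not of wedge type. Upper bounds for the trace were obtained there by Nagase \cite{Nagase}, Pati \cite{Pati}, and Li and Tian \cite{LT}. The existence of a full expansion is stated as an open problem by Grieser and Lesch \cite[Introduction]{GL}.

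We determine here how much of \eqref{eq.classical} is true in general. First, two terms always exist, with a power saving in the remainder (Theorem \ref{thm.two}). If $X$ is normal, of degree $d$ and sectional genus $\gamma$, the formula is
\begin{equation}\label{eq.intro1}
  \Tr e^{-t\Delta}=\frac1{n!\,(4t)^n}\Big(d+\frac{2n}3\big(2-2\gamma+(n-1)d\big)\,t+O(t^{1+\delta})\Big).
\end{equation}
Singularities in codimension one add an explicit correction to the second term.

Second, the expansion can break down immediately afterwards. Let $q$ be a large integer, and let $X$ be a surface with a single singular point, isomorphic to
\begin{equation}\label{eq.Sq}
  y\,(x^2+y^2-z^{2q})=z^{3q+1}.
\end{equation}
We prove in Theorem \ref{thm.main} that, for every projective embedding of $X$,
\begin{equation}\label{eq.intro2}
  \Tr e^{-t\Delta}=\frac{a_0}{t^2}+\frac{a_1}t+a_2\,t^{-1+\frac2{2q+1}}
  +t^{-1+\frac1q}\Big(a_3+\frac{a_4}{|\log t|}+O\big(|\log t|^{-3/2}\big)\Big)
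\end{equation}
with $a_4>0$. So \eqref{eq.classical} is false, and $\zeta$ has a logarithmic singularity at $1-1/q$. It follows that, for each $n\ge2$, the largest half-plane on which the zeta functions of all $n$-dimensional varieties are meromorphic is $\Re s\ge n-1$.

The mechanism is, roughly, the following. The slice of \eqref{eq.Sq} at height $z$ consists of a conic of size $|z|^q$ and a line, joined by two much thinner necks. Such a neck conducts heat at a rate inversely proportional to the logarithm of its width. The slices with $|z|^{q}$ comparable to $\sqrt t$ therefore contribute a term with a factor $1/|\log t|$. Its coefficient measures the deviation of the heat kernel of the conic from the flat one. This deviation has a sign, because a complex curve is a minimal surface. The proofs use heat kernel estimates at the local scale of the geometry, and no pseudodifferential operators.

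Several ingredients come from earlier work. Inverse logarithms are familiar in problems with an external small parameter, such as small holes \cite{Ozawa}, analytic surgery \cite{HMM}, and degenerating curves \cite{DY}. They also occur on cones for self-adjoint extensions other than the Friedrichs one \cite{KLP}. The picture of a surface singularity as a family of curves with several scales is that of Birbrair, Neumann, and Pichon \cite{BNP}. We use the regularity scale in the manner of Cheeger and Naber \cite{CN}, and we estimate it by an argument modeled on that of Choi and Schoen \cite{CS}. Stability estimates related to our Lemma \ref{lem.stab} can be found in \cite{CHQZ}.

The plan of the paper is the following. Section \ref{sec.heat} contains the two local estimates on which everything rests. In Section \ref{sec.two} we prove the two-term formula. Section \ref{sec.curves} treats plane curves with thin necks, and in Section \ref{sec.main} we deduce \eqref{eq.intro2}. In Section \ref{sec.cons} we draw the consequences for zeta functions and for Melrose's program.

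\section{Heat kernels and the regularity scale}\label{sec.heat}

We begin by fixing the notation and recalling some standard bounds.

\subsection{Preliminaries}
Riemannian manifolds have no boundary, but they need not be complete or connected. If $M$ has real dimension $m$, we write $K_M(t,x,y)$ for its minimal heat kernel, which is that of the Friedrichs extension. We say that $M$ is \emph{Gaussian up to time} $T\in(0,\infty]$ if
\begin{equation}\label{eq.gauss}
  K_M(t,x,y)\le C\,t^{-m/2}\exp\big(-\dist(x,y)^2/Ct\big),\qquad 0<t\le T.
\end{equation}
We shall use the following facts.
\begin{enumerate}[(a)]
\item The uniform bound $K_M(t,x,x)\le Ct^{-m/2}$, $t\le T$, is equivalent to a Nash inequality, so it is stable under bi-Lipschitz changes of the metric. It implies \eqref{eq.gauss} \cite{CKS,Grig}. If $T=\infty$, it also implies \eqref{eq.gauss} for $|t\,\pa_tK_M|$ \cite{Davies}. The constants depend only on $m$, $C$, and the bi-Lipschitz constant.
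\item The regular part of a projective variety is Gaussian up to time $1$ \cite{LT}.
\item A minimally immersed surface $M$ in Euclidean space, and in particular a complex curve, satisfies $K_M(t,x,x)\le1/4\pi t$ for all $t$ \cite{CLY}.
\item If $U\subset M$ is open and $x\in U$, the strong Markov property gives
\begin{equation}\label{eq.local}
  0\le K_M(t,x,x)-K_U(t,x,x)\le\sup\{K_M(s,x,y):\ s\le t,\ y\in\pa U\}.
\end{equation}
\end{enumerate}

The quantity to be estimated is the remainder
\begin{equation}\label{eq.e}
  e_M(t,x):=(4\pi t)^{m/2}K_M(t,x,x)-1-\tfrac t6\scal(x).
\end{equation}
It does not change if lengths are multiplied by $\lambda$ and $t$ by $\lambda^2$, or if $M$ is replaced by $M\times\RR^k$. Under \eqref{eq.gauss} we have $|e_M|\le C(1+t|\scal|)$.

\begin{definition}
We say that $M$ is \emph{regular at scale $\rho$ at $x$} if there is an open embedding $\varphi$ of the unit ball of $\RR^m$ into $M$, with $\varphi(0)=x$, such that the matrix of $\rho^{-2}\varphi^*g$, its inverse, and each of its derivatives are bounded.
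\end{definition}

We apply this definition to families of points and manifolds. The bounds are then understood to be uniform in the family, and constants $C$ may depend on them. For the metric induced by a holomorphic immersion, Cauchy's estimates give regularity at scale $\rho$ as soon as the immersion is defined on a ball of radius $c\rho$, with differential bounded above and below. This is the case for a closed complex submanifold of an ambient ball of radius $c\rho$ whose second fundamental form is $O(1/\rho)$, since the sheet through the center is then a graph.

\subsection{Two local estimates}
Put $\psi(\lambda):=\min(\lambda,\lambda^{3/2})$. Then
\begin{equation}\label{eq.psi}
  \psi(\lambda)\le\lambda^{1+a/2}
  \quad\text{and}\quad
  \int_0^\infty r^a\,\psi(t/r^2)\,r\,dr=C_a\,t^{1+a/2},\qquad 0<a<1.
\end{equation}

\begin{lemma}\label{lem.e}
Let $M$ be Gaussian up to time $T\ge\rho^2$ and regular at scale $\rho$ at $x$. Then
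$$
  |e_M(t,x)|\le C\min(t/\rho^2,\,t^2/\rho^4)\le C\psi(t/\rho^2),\qquad t\le T.
$$
\end{lemma}

\begin{proof}
We rescale so that $\rho=1$. For $t\ge1$ we use $|e_M|\le C(1+t|\scal|)$. For $t\le1$ we extend the metric from half of the chart to a torus, with uniform bounds. The expansion of Minakshisundaram and Pleijel \cite{MP} gives $e=O(t^2)$ on the torus, uniformly for such metrics. By \eqref{eq.local}, the two heat kernels differ at $(x,x)$ by $O(t^\infty)$.
\end{proof}

The next lemma requires regularity at one point only. Elsewhere the manifolds may have arbitrarily thin necks. It will matter that the exponent depends only on the dimension.

\begin{lemma}\label{lem.stab}
Let $(M,g)$ and $(M',g')$ be Gaussian up to time $T\ge\rho^2$, and regular at scale $\rho$ at $x$ and $x'$ respectively. Let $U\subset M$ and $U'\subset M'$ be open sets containing the balls of radius $\rho/\eta$ about $x$ and $x'$. Suppose that $F:U\to U'$ is a diffeomorphism with $F(x)=x'$ and $(1+\eta)^{-1}g\le F^*g'\le(1+\eta)g$. Then, for $t\le T$,
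$$
  |e_M(t,x)-e_{M'}(t,x')|\le C\eta^{c_m}\,\psi(t/\rho^2),
  \qquad c_m:=\frac1{4(m+2)(m+3)}.
$$
\end{lemma}

\begin{proof}
We may take $\rho=1$ and, by Lemma \ref{lem.e}, we may take $\eta$ small. Put
$$
  \sigma=\eta^{1/(2m+4)},\qquad \Lambda=\sigma^{-1/(m+3)},
$$
and assume first that $\Lambda^{-1}\le t\le\Lambda$. By \eqref{eq.gauss} and \eqref{eq.local}, replacing $M,M'$ by $U,U'$ changes the heat kernels at $x,x'$ by $O(\eta^m)$.

We identify $U'$ with $U$. The two Dirichlet forms $\cE,\cE'$ have the same domain. They differ by a factor $1+O(\eta)$, and so do the two volume elements. Let $f\ge0$ be a smooth function of $g$-integral one, supported within distance $\sigma$ of $x$, with $\|f\|\le C\sigma^{-m/2}$ and $\|f\|_{H^1}\le C\sigma^{-m/2-1}$. Let $u$ and $u'$ be the two heat evolutions of $f$ in $U$, and put $w=u-u'$. Testing both equations against $w$ gives
$$
  \tfrac12\tfrac{d}{dt}\|w\|_{g'}^2+\cE'(w)
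  \le C\eta\big(\|\pa_tu\|\,\|w\|+\cE(u)+\cE(w)\big).
$$
The energy identities give $\|w\|\le C\|f\|$, $\int_0^\infty(\cE(u)+\cE(w))\,dt\le C\|f\|^2$, and $\int_0^\infty\|\pa_tu\|^2dt\le\cE(f)$. Hence $\|w(t)\|^2\le C\eta(1+\sqrt t)\|f\|_{H^1}^2$, and
$$
  |\langle w(t),f\rangle|\le C\eta^{1/2}\Lambda^{1/4}\sigma^{-m-1}=C\Lambda^{1/4}\sigma .
$$
By interior parabolic estimates, both heat kernels are Lipschitz near $(x,x)$, with constant $C\Lambda^{(m+1)/2}$. So $\langle u(t),f\rangle$ and $\langle u'(t),f\rangle$ are within $C\sigma\Lambda^{(m+1)/2}$ of the values of these kernels at $(x,x)$. Altogether,
$$
  t^{m/2}\,|K_M(t,x,x)-K_{M'}(t,x',x')|\le C\Lambda^{m+1}\sigma=C\Lambda^{-2}.
$$

Taking $t=\Lambda^{-1}$ and using Lemma \ref{lem.e}, we find that the scalar curvatures at $x$ and $x'$ differ by $O(\Lambda^{-1})$. Therefore $|e_M-e_{M'}|\le Ct/\Lambda$ for $\Lambda^{-1}\le t\le\Lambda$. The same bound holds for $t\ge\Lambda$ by \eqref{eq.gauss}. Finally, Lemma \ref{lem.e} gives $|e_M-e_{M'}|\le Ct^2$ for all $t\le T$. Thus
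$|e_M-e_{M'}|\le C\min(t^2,t/\Lambda)\le C\Lambda^{-1/2}\psi(t)$, and $\Lambda^{-1/2}=\eta^{c_m}$.
\end{proof}

\section{The first two coefficients}\label{sec.two}

\emph{In this section $X\subset\PP^N$ is an arbitrary irreducible variety of dimension $n$ and degree $d$, with singular set $\Sigma$.} Ambient distances and balls refer to the chordal distance, which is a semi-algebraic function.

\subsection{Invariants of the variety}
Let $\nu:\tilde X\to X$ be the normalization. The preimage in $\tilde X$ of a general linear subspace of codimension $n-1$ is a smooth curve, whose genus $\gamma$ is the \emph{sectional genus}. The letter $D$ will run over the components of $\nu^{-1}(\Sigma)$ of dimension $n-1$. There are none if $X$ is normal. We denote by $d_D$ the degree of $D$ with respect to $\nu^*\mathcal O(1)$, and by $\mu_D$ the order of vanishing along $D$ of the ideal of $\nu(D)$. For the induced metrics,
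\begin{equation}\label{eq.vol}
  \vol(X_0)=\pi^nd/n!,\qquad \vol(D)=\pi^{n-1}d_D/(n-1)!.
\end{equation}

Let $Y\to X$ be a resolution, which is an isomorphism over $X_0$, such that the Gauss map extends holomorphically to $Y$. Then $TX_0$ extends to a holomorphic Hermitian bundle $\hat T\to Y$, the Nash bundle. Let $\beta$ be the pull-back of the K\"ahler form of the Grassmannian by the Gauss map. It is a closed semipositive $(1,1)$-form, and its trace is a constant multiple of $|\II|^2$, where $\II$ is the second fundamental form. Since $\beta$ is smooth on $Y$, both $|\II|^2$ and $\scal$ are integrable on $X_0$. Consequently
\begin{equation}\label{eq.trace}
  (4\pi t)^n\Tr e^{-t\Delta}=\vol(X_0)+\frac t6\int_{X_0}\scal\,dV+\int_{X_0}e_{X_0}(t,x)\,dV.
\end{equation}

We recall Lelong's theorem \cite[Chapter III, \S5]{Demailly}. For a closed positive current of bidimension $(k,k)$ in a Euclidean ball, the mass in the concentric ball of radius $r$, divided by $r^{2k}$, is non-decreasing in $r$. In particular, a projective variety of dimension $k$ has volume comparable to $r^{2k}$ in every ball of radius $r\le1$ centered on it.

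\subsection{Singularities in codimension one}
The following lemma is trivial for normal varieties, where one takes $W=\emptyset$.

\begin{lemma}\label{lem.tube}
There are a semi-algebraic set $W\subset X_0$, an algebraic set $\Sigma'\subset\Sigma$ of dimension at most $n-2$, and $\delta>0$, such that $W\cup\Sigma$ is a neighborhood of $\Sigma\smallsetminus\Sigma'$ in $X$ and
$$
  \int_We_{X_0}(t,x)\,dV=\frac{\pi t}3\sum_D\vol(D)\Big(\frac1{\mu_D}-\mu_D\Big)+O(t^{1+\delta}).
$$
\end{lemma}

\begin{proof}
Fix $D$ and write $\mu=\mu_D$. Choose affine coordinates $z_1,\dots,z_N$, put $w=(z_1,\dots,z_{n-1})$, and choose polynomials $f_1,\dots,f_{N-n+1}$ vanishing on $\nu(D)$, so that $w$ and the $f_j$ are coordinates on $\CC^N$ at a general point of $\nu(D)$. We may assume that $f:=f_1$ vanishes to order exactly $\mu$ along $D$. At a general point of $D$ the space $\tilde X$ is smooth, the functions $w$ and $v=f^{1/\mu}$ are coordinates, and each $f_j/f$ is holomorphic. Since $\mu f\,dv=v\,df$, each $df_j$ is a combination of $dw$ and $df$ with holomorphic coefficients. Hence
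\begin{equation}\label{eq.frame}
  dw_1,\ \dots,\ dw_{n-1},\ df=\mu v^{\mu-1}dv
\end{equation}
is a frame of $\hat T^*$ there. In this frame $g$ is a smooth, positive definite Hermitian matrix $H$.

All this holds outside an algebraic set $Z\subsetneq D$, in which we include the intersections with the other components of $\nu^{-1}(\Sigma)$. The data are semi-algebraic. The \L ojasiewicz inequality therefore provides a function $r(y)=c\dist(y,Z)^k$ on $D\smallsetminus Z$, with $c$ small, that has the following properties. (We use a projective embedding of $\tilde X$, and $r$ is constant if $Z=\emptyset$.) The map $(w-w(y),v)$ identifies a neighborhood of $y$ with the polydisc of radius $r(y)$. This neighborhood meets $\nu^{-1}(\Sigma)$ only in $\{v=0\}$. On it, $H$, $H^{-1}$, and the first derivatives of $H$ are bounded by $1/r(y)$. The discs $\{w=w(y)\}$ in these neighborhoods are pairwise disjoint as $y$ and $D$ vary.

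Let $M_y=\CC^{n-1}\times\CC^*$, with the metric given by the constant matrix $H(y)$ in the frame \eqref{eq.frame}. It is isometric to $\CC^{n-1}\times\mathcal C_\mu$, where $\mathcal C_\mu$ is the flat cone of angle $2\pi\mu$ without its vertex. For $x$ in the disc $\{w=w(y)\}$, let $s=s(x)$ be the distance in $M_y$ from $x$ to $\{v=0\}$. We define $W$ to be the union, over $D$ and $y$, of the punctured discs $0<s<r(y)^{30\mu}$. We let $\Sigma'$ be the image of the sets $Z$ and of the components of $\nu^{-1}(\Sigma)$ of dimension less than $n-1$. The assertion about neighborhoods holds because $\nu$ is finite.

On the ball of radius $s^{1/2}$ about $x$ in $M_y$ we have $|w-w(y)|+|v|\le C(s/r(y))^{1/(2\mu)}$. So $g$ differs there from the metric of $M_y$ by a factor $1+O(s^{1/(4\mu)})$. Both metrics are regular at scale $s$ at $x$, the first by Cauchy's estimates in the coordinates $(w,f)$. Lemma \ref{lem.stab} gives
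$$
  |e_{X_0}(t,x)-e_{\mathcal C_\mu}(t,s)|\le Cs^a\,\psi(t/s^2)
$$
for some $a\in(0,1)$. Similarly, $dV=(1+O(s^a))\,dV_D(y)\,dA$ on $W$, where $dA$ is the area element of $\mathcal C_\mu$. By \eqref{eq.psi}, these two errors contribute $O(t^{1+a/2})$.

Extending the integration over each disc to the whole cone costs, by Lemma \ref{lem.e}, at most $Ct^{1+a/2}\int_Dr(y)^{-30\mu a}\,dV_D$. This integral is finite if $a$ is small. It remains to use the known value \cite{Cheeger}
$$
  \int_{\mathcal C_\mu}\Big(K_{\mathcal C_\mu}(t,x,x)-\frac1{4\pi t}\Big)dA=\frac1{12}\Big(\frac1\mu-\mu\Big). \qedhere
$$
\end{proof}

\subsection{The volume of the region of high curvature}
For $x\in X_0$ we put
$$
  \rho(x):=\min\Big\{1,\ \dist(x,\Sigma),\ \inf_{y\in X_0}\big(\dist(x,y)+|\II(y)|^{-1}\big)\Big\}.
$$
This function is positive, semi-algebraic, and $1$-Lipschitz. In $B(x,\rho(x)/2)$ the variety is smooth and $|\II|\le2/\rho(x)$. So $X_0$ is regular at scale $\rho(x)$ at $x$.

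\begin{lemma}\label{lem.rho}
There is $a>0$ such that $\int_{X_0\smallsetminus W}\rho^{-2-a}\,dV<\infty$.
\end{lemma}

\begin{proof}
Let $V(r)$ be the volume of $\{\rho<r\}\smallsetminus W$. By the theorem of Comte, Lion, and Rolin \cite{CLR}, the volume of a bounded semi-algebraic family is a polynomial in subanalytic functions of the parameter and their logarithms. Hence either $V$ vanishes near $0$, or $V(r)\sim c\,r^{\alpha}|\log r|^k$ with $k\ge0$. It is therefore enough to prove that $V(r)=o(r^2)$.

We first consider the set $E_r$ of points with $\rho(x)<r$ and $\dist(x,\Sigma)>10r$. For $x\in E_r$ the infimum defining $\rho(x)$ is attained at some $y\in B(x,r)$. Put $s=|\II(y)|^{-1}<r$. By minimality, $|\II|\le2/s$ on $X\cap B(y,s/2)$. The sheet through $y$ is thus a graph at scale $s$, on which $|\nabla\II|\le C/s^2$. It follows that $\int_{B(y,s)}|\II|^2\ge cs^{2n-2}$. Lelong's theorem for the current $\beta\wedge[X]$, in an affine chart centered at $y$, now yields
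$$
  \int_{X\cap B(x,2r)}|\II|^2\,dV\ge c\,r^{2n-2}.
$$
We apply this to a maximal $4r$-separated subset of $E_r$. The balls of radius $2r$ about its points are disjoint, and $\rho<3r$ on them. The balls of radius $4r$ cover $E_r$. Since $|\II|^2$ is integrable, we obtain
$$
  \vol(E_r)\le Cr^2\int_{\{\rho<3r\}}|\II|^2\,dV=o(r^2).
$$

Next, let $S$ be a compact neighborhood of $\Sigma'$ in $\Sigma$. For small $r$, every point of $X_0\smallsetminus W$ within $10r$ of $\Sigma$ is within $10r$ of $S$. By Lelong's lower bound on each component of $\Sigma$, the set $S$ can be covered by $Cr^{2-2n}(\vol_{2n-2}(S)+o(1))$ balls of radius $r$. So these points fill a volume at most $Cr^2(\vol_{2n-2}(S)+o(1))$. Since $\vol_{2n-2}(S)$ can be made arbitrarily small, $V(r)=o(r^2)$.
\end{proof}

We can now prove the first of our two theorems.

\begin{theorem}\label{thm.two}
For every irreducible complex projective variety $X$ there is $\delta>0$ such that, as $t\to0$,
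$$
  \Tr e^{-t\Delta}=\frac1{n!\,(4t)^n}\Big(d+\frac{2n}3\,\chi_X\,t+O(t^{1+\delta})\Big),
$$
where
$$
  \chi_X:=2-2\gamma+(n-1)d+\sum_Dd_D\,\frac{(\mu_D-1)^2}{2\mu_D}.
$$
\end{theorem}

\begin{proof}
We evaluate the terms of \eqref{eq.trace}. Lemmas \ref{lem.e} and \ref{lem.rho}, together with \eqref{eq.psi}, give $\int_{X_0\smallsetminus W}|e_{X_0}|\,dV=O(t^{1+a/2})$. The integral over $W$ is given by Lemma \ref{lem.tube}.

The Ricci form extends smoothly to $Y$ and represents $2\pi c_1(\hat T)$. Hence $\int\scal\,dV$ is $4\pi^n/(n-1)!$ times the degree of $\hat T$ on a general curve section. This curve avoids any given subset of $\tilde X$ of codimension two. By \eqref{eq.frame}, we have $\det\hat T^*=K_{\tilde X}-\sum(\mu_D-1)D$ in codimension one. The adjunction formula then shows that the degree in question is
$$
  2-2\gamma+(n-1)d+\sum_Dd_D(\mu_D-1).
$$
The theorem follows by adding the terms, using \eqref{eq.vol}.
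\end{proof}

\section{Plane curves with thin necks}\label{sec.curves}

\emph{In this section $\CC^2$ carries an arbitrary constant Hermitian metric, and $P$ is a polynomial on $\CC^2$ with the following two properties.}
\begin{enumerate}[(i)]
\item The homogeneous part of top degree is a product of distinct linear forms.
\item The components of $\{P=0\}$ are smooth and meet only in ordinary double points $p_1,\dots,p_l$, where $l\ge1$.
\end{enumerate}

\subsection{The renormalized trace}
For small $\ep\ne0$ the curve $C_\ep=\{P=\ep\}$ is smooth. We denote by $C_0$ the \emph{disjoint} union of the components of $\{P=0\}$, and by $K_0$ its heat kernel. Let $\cP\subset C_0$ be the set of the $2l$ points lying over the nodes. For $p\in\cP$, let $p'$ be the other point over the same node.

We now write $\rho(x)=\min_j|x-p_j|$. Fix a small $\ep_0>0$. On $\{|P|\le\ep_0\}$ the two assumptions give
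\begin{equation}\label{eq.P}
  |\nabla P|\ge c\min(\rho,1),\qquad |\nabla^2P|\le C|\nabla P|/\rho,\qquad \rho\ge c|P|^{1/2}.
\end{equation}
So $C_\ep$ is regular at scale $\rho(x)$ at $x$, uniformly in $\ep$. Let $V$ be the vector field orthogonal to the level sets of $P$ with $dP(V)=1$. By \eqref{eq.P},
\begin{equation}\label{eq.V}
  |V|\le C/\min(\rho,1),\qquad|\nabla V|\le C/\min(\rho,1)^2.
\end{equation}
The degrees of $C_\ep$ and of its Gauss map are bounded. Hence $C_\ep$ has area $O(r^2)$ in every ball of radius $r$, and $\int_{C_\ep}|\scal|\,dA\le C$.

We define, also for $\ep=0$,
$$
  \theta_\ep(t):=\frac1{4\pi t}\int_{C_\ep}e_{C_\ep}(t,x)\,dA.
$$
Using $|e|\le C(1+t|\scal|)$ where $\rho\le\sqrt t$, and Lemma \ref{lem.e} elsewhere, we get $|\theta_\ep(t)|\le C$. The curve $C_0$ is regular at scale $1+|x|$, so that $|\theta_0(t)|\le C\min(t,1)$.

Let $Q_j$ be the quadratic part of $P$ at $p_j$, and let $\vartheta_j$ be the renormalized trace of the hyperbola $\{Q_j=1\}$, defined in the same way. It also satisfies $|\vartheta_j(t)|\le C\min(t,1)$. By scaling, the renormalized trace of $\{Q_j=\ep\}$ is $\vartheta_j(t/|\ep|)$.

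\subsection{The flux through a neck}
We put $L:=\log(1/|\ep|)$.

\begin{proposition}\label{prop.neck}
Let $A>0$. As $\ep\to0$, uniformly for $L^{-A}\le t\le L^A$,
$$
  \theta_\ep(t)=\theta_0(t)+\frac l3-\frac{2\pi t}L\sum_{p\in\cP}K_0(t,p,p)+O\Big(\frac{\log^2L}{L^2}\Big).
$$
\end{proposition}

\begin{proof}
We first make $C_\ep$ isometric to $C_0$ outside the necks. We then express the difference of the heat kernels through the flux into the necks, and finally we compute this flux. Three radii will be used:
$$
  r_1=L^{-A-2},\qquad r_2=r_1^{10},\qquad r_3=r_2^{10}.
$$
All of them are much larger than any positive power of $|\ep|$.

\smallskip
\emph{Step 1.} At each node choose holomorphic coordinates $(u,v)$ with $P=uv$, on a bidisc of fixed radius $2r_0$. Let $N_r\subset C_\ep$ be the union of the $l$ annuli $\{|u|,|v|\le r\}$. Its area is $O(r^2)$. Let $u_p$ be the coordinate induced on $C_0$ at $p\in\cP$, and let $\Omega_r\subset C_0$ be the complement of the discs $\{|u_p|\le r\}$.

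Outside $N_{|\ep|^{1/4}}$, replacing the smaller of $u$ and $v$ by zero maps $N_{2r_0}$ conformally into $C_0$, and changes the metric by a factor $1+O(|\ep|^{1/2})$. Away from the nodes, the time-one map of $-\ep V$ takes $C_\ep$ to $C_0$, and is $O(|\ep|)$-close to the identity in $C^1$. We patch these maps in $N_{2r_0}\smallsetminus N_{r_0}$. This identifies $C_\ep\smallsetminus N_r$ with $\Omega_r$ for $|\ep|^{1/4}\le r\le r_0$.

Interpolating between the two metrics, we obtain a metric $\hat g$ on $C_\ep$ that equals the metric of $C_0$ outside $N_{2|\ep|^{1/4}}$, is conformal on $N_{r_0}$, and differs from the induced metric by a factor $1+O(|\ep|^{1/2})$. Its heat kernel $\hat K$ and the derivative $t\,\pa_t\hat K$ satisfy Gaussian bounds for all times.

We apply Lemma \ref{lem.stab} to the identity map of $C_\ep$. It shows that passing to $\hat g$ changes the contribution of $\Omega_{r_1}$ to $\theta_\ep(t)$ by $O(|\ep|^{c_2/2}t^{1/2}/r_1)$. Each boundary circle of $N_{r_1}$ has total geodesic curvature $2\pi+O(r_1)$. By the Gauss--Bonnet theorem, $\int_{N_{r_1}}\scal\,dA=-8\pi l+O(r_1)$. So $N_{r_1}$ contributes $l/3+O(r_1+r_1^2/t)$ to $\theta_\ep(t)$. The discs of radius $r_1$ contribute $O(r_1^2+r_1^2/t)$ to $\theta_0(t)$. Therefore
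\begin{equation}\label{eq.step1}
  \theta_\ep(t)-\theta_0(t)=\frac l3+\int_{\Omega_{r_1}}(\hat K-K_0)(t,x,x)\,dA+O(L^{-2}).
\end{equation}

\smallskip
\emph{Step 2.} Fix $x\in\Omega_{r_1}$, and put
$$
  h(s,\cdot)=\hat K(s,x,\cdot),\qquad \cG(s)=s^{-1}\exp(-\rho(x)^2/Cs).
$$
The constant in $\cG$ may increase from one formula to the next. On $N_{2r_2}$ we have
\begin{equation}\label{eq.h}
  0\le h\le C\cG(s)\le Cr_1^{-2},\qquad|\pa_sh|\le Cr_1^{-4}.
\end{equation}
Let $y\in\overline\Omega_{r_2}$ and $s\le L^A$. The Gaussian bound for $K_0$ and the identity $\frac1{\s@igma(s-\s@igma)}=\frac1s\big(\frac1\s@igma+\frac1{s-\s@igma}\big)$ give
\begin{equation}\label{eq.conv}
\begin{gathered}
  \int_0^sK_0(\sigma,p,y)\,d\sigma\le C\log L,\\
  \int_0^s\cG(\sigma)K_0(s-\sigma,p,y)\,d\sigma\le C\cG(s)\log L.
\end{gathered}
\end{equation}

Write $u_p=e^{\tau+i\phi}$ and $k(\sigma,\cdot)=K_0(s-\sigma,y,\cdot)$. We differentiate $\int_{\Omega_{r_3}}h(\sigma)k(\sigma)\,dA$ in $\sigma$ and use Green's formula. This gives
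$$
  (\hat K-K_0)(s,x,y)=-\sum_{p\in\cP}\int_0^s\!\!\int_{|u_p|=r_3}(k\,\pa_\tau h-h\,\pa_\tau k)\,d\phi\,d\sigma .
$$
By interior estimates, $|\nabla k|\le Cr_2^{-3}$ for $|u_p|\le r_2/4$, and $|\pa_\tau h|\le Cr_1^{-2}$ for $|u_p|=r_3$. On the circle of integration we thus have $k=k(\sigma,p)+O(r_3r_2^{-3})$ and $\pa_\tau k=O(r_3r_2^{-3})$. In terms of the fluxes
$$
  a_p(\sigma):=\int_{|u_p|=r_3}\pa_\tau h(\sigma,\cdot)\,d\phi,
$$
we obtain
\begin{equation}\label{eq.duhamel}
  (\hat K-K_0)(s,x,y)=-\sum_{p\in\cP}\int_0^sa_p(\sigma)K_0(s-\sigma,p,y)\,d\sigma+O(r_1^7).
\end{equation}

\smallskip
\emph{Step 3.} In the conformal coordinates $(\tau,\phi)$, the component of $N_{r_2}$ at $p$ is a cylinder of length $L'=L+2\log r_2=L+O(\log L)$. By the heat equation and \eqref{eq.h}, the flux of $h$ through each circle $\{\tau=\mathrm{const}\}$ of this cylinder is $a_p+O(r_2^2r_1^{-4})$. Let $h_p$ be the mean of $h$ over $\{|u_p|=r_2\}$. Integrating in $\tau$, we find
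\begin{equation}\label{eq.flux}
  a_p(s)=\frac{2\pi}{L'}\big(h_p(s)-h_{p'}(s)\big)+O(r_1^7).
\end{equation}
In particular, $|a_p(s)|\le C\cG(s)/L+Cr_1^7$. We insert this bound in \eqref{eq.duhamel}, with $|u_p(y)|=r_2$. For such $y$ we have $K_0(s,x,y)=K_0(s,x,p)+O(r_2r_1^{-3})$. With \eqref{eq.conv}, this gives
$$
  h_p(s)=K_0(s,x,p)+O\big((\cG(s)/L+r_1^7)\log L\big).
$$
Then \eqref{eq.flux} improves to
$$
  a_p(s)=\frac{2\pi}L\big(K_0(s,x,p)-K_0(s,x,p')\big)+O\Big(\cG(s)\frac{\log L}{L^2}+r_1^7\Big).
$$
We use \eqref{eq.duhamel} once more, now with $y=x$. The points $p$ and $p'$ lie on different components of $C_0$, so the cross terms vanish, and
\begin{multline}\label{eq.point}
  (\hat K-K_0)(t,x,x)=-\frac{2\pi}L\sum_{p\in\cP}\int_0^tK_0(s,x,p)K_0(t-s,p,x)\,ds\\
  +O\Big(\cG(t)\frac{\log^2L}{L^2}+r_1^6\Big).
\end{multline}

We integrate \eqref{eq.point} over $\Omega_{r_1}\cap\{\rho\le1/r_1\}$. This set has area $O(r_1^{-2})$, and $\int\cG(t)\,dA\le C$. So the error is $O(L^{-2}\log^2L)$. Where $\rho>1/r_1$, both the left hand side and the main term are $O(\cG(t))$, by \eqref{eq.local} and \eqref{eq.gauss}. Their integrals over that region are $O(L^{-\infty})$. On the disc $\{|u_p|\le r_1\}$ the main term is $O(t^{-1}\log(2+t/|u_p|^2))$, which has integral $O(L^{-2})$. We may therefore integrate the main term over all of $C_0$. By the semigroup property, the result is $-2\pi tL^{-1}\sum_pK_0(t,p,p)$. In view of \eqref{eq.step1}, the proposition follows.
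\end{proof}

\subsection{Separation of the two scales}
We subtract from $\theta_\ep$ the contributions of the limit curve and of the necks:
\begin{equation}\label{eq.R}
  R(t,\ep):=\theta_\ep(t)-\theta_0(t)-\sum_{j=1}^l\vartheta_j(t/|\ep|).
\end{equation}

\begin{proposition}\label{prop.R}
Let $b:=c_2/4=1/320$.

\emph{(i)} We have $|R(t,\ep)|\le C\min(t^b,1)$ for all $t>0$ and all small $\ep\neq0$.

\emph{(ii)} For each $A>0$, as $\ep\to0$, uniformly for $L^{-A}\le t\le L^A$,
$$
  R(t,\ep)=\frac1{2L}\sum_{p\in\cP}\big(1-4\pi tK_0(t,p,p)\big)+O\Big(\frac{\log^2L}{L^2}\Big).
$$
\end{proposition}

\begin{proof}
Proposition \ref{prop.neck} applies also to the polynomial $Q_j$, whose limit curve is a pair of lines. It gives $\vartheta_j(t/|\ep|)=\frac13-\frac1L+O(L^{-2}\log^2L)$. Subtracting proves (ii).

Each term of \eqref{eq.R} is bounded, so in (i) we may assume $t\le1$. The holomorphic Morse lemma gives a biholomorphism $\Phi_j$ from a neighborhood of $p_j$ to a neighborhood of $0$, with $d\Phi_j(p_j)$ the identity and $P=Q_j\circ\Phi_j$. We fix smaller neighborhoods that correspond under $\Phi_j$. The parts of $C_\ep$ and of the hyperbolas $\{Q_j=\ep\}$ outside these neighborhoods contribute $O(t)$ to $R$, by Lemma \ref{lem.e}. So does $\theta_0$.

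Let $x\in C_\ep$ lie near $p_j$, and put $\rho=\rho(x)$. On $B(p_j,\rho^{1/2})$ the map $\Phi_j$ changes the metric by a factor $1+O(\rho^{1/2})$. Lemma \ref{lem.stab}, with $\eta=C\rho^{1/2}$, gives
$$
  |e_{C_\ep}(t,x)-e_{\{Q_j=\ep\}}(t,\Phi_j(x))|\le C\rho^{2b}\psi(t/\rho^2).
$$
The Jacobian of $\Phi_j$ at $x$ is $1+O(\rho)$, which produces a smaller error. The area bound and \eqref{eq.psi} now give $|R|\le Ct^b$.
\end{proof}

\section{A surface with no classical expansion}\label{sec.main}

\emph{From now on $P(x,y)=y(x^2+y^2-1)$.} Then $C_0$ is the disjoint union of a line and a smooth conic, and $l=2$. We write $\xi=(x,y)$ and denote by $S\subset\CC^3$ the surface \eqref{eq.Sq}. Its slice at height $z\ne0$ is the dilated curve $z^qC_z$. These slices are smooth for small $z$, and the slice at $z=0$ consists of three distinct lines. So the origin is an isolated hypersurface singularity, and in particular it is normal.

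Projective surfaces having this as their only singularity exist. One takes the projective closure of $S$ and resolves its other singularities.

\begin{theorem}\label{thm.main}
Let $q\ge2000$. Let $X\subset\PP^N$ be a projective surface with exactly one singular point, at which it is analytically isomorphic to $(S,0)$. Put $\ell=\log(1/t)$. Then there are real constants $a_0,\dots,a_4$, with $a_4>0$, such that, as $t\to0$,
$$
  \Tr e^{-t\Delta}=a_0t^{-2}+a_1t^{-1}+a_2t^{-1+\frac2{2q+1}}
  +t^{-1+\frac1q}\big(a_3+a_4\ell^{-1}+O(\ell^{-3/2})\big).
$$
\end{theorem}

The proof has two parts. We first replace $X_0$, near each of its points, by the product of a slice with $\CC$. We then insert the results of Section \ref{sec.curves}.

\subsection{Reduction to the slices}
The Zariski tangent space of $S$ at $0$ is $\CC^3$. So the embedding of $(S,0)$ in $\PP^N$ extends to a holomorphic embedding of a neighborhood of $0$ in $\CC^3$, and $g$ is the restriction of a smooth K\"ahler metric on that neighborhood. Let $g_*$ be the constant metric given by its value at $0$, and put $\kappa=|\pa_z|_{g_*}^2$, the squared length of $(0,0,1)$.

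We give $\CC^2=\CC^3/\{\xi=0\}$ the quotient metric of $g_*$, and we use this metric in Section \ref{sec.curves}. For any curve $C\subset\CC^2$, the cylinder $(C\times\CC,g_*)$ is isometric to the Riemannian product of $C$ and a plane. Its volume element is $\kappa\,dA\,d^2z$.

\begin{proposition}\label{prop.slice}
For $r_0>0$ small there is $\delta>0$ such that
$$
  \int_{X_0}e_{X_0}(t,\cdot)\,dV=4\pi\kappa\,t\int_{|z|<r_0}\theta_z\big(t/|z|^{2q}\big)\,d^2z+O\big(t^{1+\frac1q+\delta}\big).
$$
\end{proposition}

\begin{proof}
By scaling, the first term on the right is the integral of $e_{z^qC_z}(t,\xi)$ over $S\cap\{|z|<r_0\}$ with respect to $\kappa\,dA\,d^2z$. Put
$$
  \rho(\xi,z):=\min_j|\xi-z^qp_j|.
$$
The slice through $(\xi,z)$ is regular at scale $\rho$, and $\rho\ge c|z|^{q+1/2}$ by \eqref{eq.P}. Let
$$
  \Omega=S\cap\{0<|z|<r_0,\ |\xi|\le|z|^2\}.
$$

We claim that the complement of $\Omega$ contributes $O(t^{5/4})$ to each side. For $|\xi|\ge|z|^2$ and $|z|<r_0$, the function $\rho$ is comparable to $|\xi|$. On the right, Lemma \ref{lem.e} therefore bounds the contribution by
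$$
  Ct^{5/4}\int_{|z|<r_0}\int_{|\xi|\ge|z|^2}|\xi|^{-5/2}\,dA\,d^2z\le Ct^{5/4}\int_{|z|<r_0}|z|^{-1}d^2z.
$$
On the left, the complement of a neighborhood of the singular point contributes $O(t^2)$. Let $(\xi,z)\in S$ be near $0$, with $|\xi|\ge|z|^2$. On the ball of radius $c|\xi|$ about this point, the equation of $S$ is $O(|\xi|^3)$, and its $\xi$-gradient is comparable to $|\xi|^2$. So $X_0$ is regular at scale $|\xi|$ there. The part of this region where $r\le|\xi|\le2r$ is covered by $O(1/r)$ balls of radius $r$, and hence has volume $O(r^3)$. Thus $|\xi|^{-5/2}$ is integrable on the region, and Lemma \ref{lem.e} proves the claim.

Now fix $(\xi_0,z_0)\in\Omega$. For $|z-z_0|<|z_0|/2$, let $\Psi_z:C_{z_0}\to C_z$ be the time-one map of the vector field $(z-z_0)V$. Along its trajectories $|P|\ge|z_0|/2$. By \eqref{eq.P} and \eqref{eq.V}, we have there $|V|\le C|z_0|^{-1/2}$ and $|\nabla V|\le C/|z_0|$. Gronwall's inequality shows that the differential of $\Psi_z$ is within $C|z-z_0|/|z_0|$ of the identity, and that the first derivatives of $\Psi_z$ in $z$ are $O(|z_0|^{-1/2})$. The map
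$$
  \Theta(\xi,z):=\big(z^q\,\Psi_z(z_0^{-q}\xi),\ z\big)
$$
is a diffeomorphism from the part of the cylinder $z_0^qC_{z_0}\times\CC$ over the disc $|z-z_0|<|z_0|/2$ onto the corresponding part of $S$. It is the identity for $z=z_0$. On the set
$$
  |\xi|<|z_0|^{3/2},\qquad|z-z_0|<|z_0|^{3/2},
$$
its differential is within $C|z_0|^{1/2}$ of the identity, and the ambient metric is $g_*+O(|z_0|)$. This set and its image contain the intrinsic balls of radius $c|z_0|^{3/2}$ about $(\xi_0,z_0)$, whereas $\rho(\xi_0,z_0)\le C|z_0|^2$.

In particular the sheet of $S$ through $(\xi_0,z_0)$, like that of the cylinder, is a graph of bounded slope at scale $\rho$. So $X_0$ is regular at that scale, and Lemma \ref{lem.stab} applies with $\eta=C|z_0|^{1/2}$. We conclude that, on $\Omega$,
\begin{gather*}
  |e_{X_0}(t,(\xi,z))-e_{z^qC_z}(t,\xi)|\le C|z|^{c_4/2}\,\psi(t/\rho^2),\\
  dV=\big(1+O(|z|^{1/2})\big)\,\kappa\,dA\,d^2z.
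\end{gather*}
For $0<a<1$, the area bound gives $\int_{z^qC_z}\rho^{-2-a}dA\le C|z|^{-a(q+1/2)}$. The two integrals over $\Omega$ therefore differ by at most
$$
  Ct^{1+a/2}\int_{|z|<r_0}|z|^{c_4/2-a(q+1/2)}\,d^2z.
$$
The last integral is finite if $a(q+1/2)<2+c_4/2$. Since $1/q<c_4/2=1/336$, this holds for some $a>2/q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}
By \eqref{eq.trace} and Proposition \ref{prop.slice}, we have to expand
$$
  I(t):=\int_{|z|<r_0}\theta_z(t/|z|^{2q})\,d^2z,
$$
which enters the trace with the factor $\kappa/4\pi t$. By \eqref{eq.R}, the integrand equals
$$
  \sum_j\vartheta_j\big(t/|z|^{2q+1}\big)+\theta_0\big(t/|z|^{2q}\big)+R\big(t/|z|^{2q},z\big).
$$
The functions $\vartheta_j(\tau)$ and $\theta_0(\tau)$ are $O(\min(\tau,1))$. We may thus integrate the first two terms over all of $\CC$, with an error $O(t)$. By homogeneity, their integrals are then constant multiples of $t^{2/(2q+1)}$ and $t^{1/q}$.

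In the third term we substitute $z=(t/\tau)^{1/(2q)}e^{i\phi}$. Its integral becomes
\begin{equation}\label{eq.third}
  \frac{t^{1/q}}{2q}\int_{t/r_0^{2q}}^\infty\int_0^{2\pi}R(\tau,z)\,d\phi\ \frac{d\tau}{\tau^{1+1/q}}.
\end{equation}
Note that $2/(bq)=640/q<1/3$. By Proposition \ref{prop.R}(i), the range $\tau<\ell^{-2/b}$ contributes $O(\ell^{-2+2/(bq)})$ to the double integral, and the range $\tau>\ell^{2q}$ contributes $O(\ell^{-2})$. In the remaining range,
$$
  L=\log\frac1{|z|}=\frac{\ell+O(\log\ell)}{2q}.
$$
So Proposition \ref{prop.R}(ii) applies there, with $A=2q+1$, and gives
$$
  R(\tau,z)=\frac q\ell\sum_{p\in\cP}\big(1-4\pi\tau K_0(\tau,p,p)\big)+O\Big(\frac{\log^2\ell}{\ell^2}\Big).
$$
The error contributes $O(\ell^{-2+2/(bq)}\log^2\ell)$ to the double integral. All three errors are $O(\ell^{-3/2})$. Since $1-4\pi\tau K_0(\tau,p,p)=O(\min(\tau,1))$, we may integrate the main term over $(0,\infty)$ with an error of the same order. Thus \eqref{eq.third} equals
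$$
  t^{1/q}\Big(\frac\pi\ell\sum_{p\in\cP}J_p+O(\ell^{-3/2})\Big),
  \qquad J_p:=\int_0^\infty\big(1-4\pi\tau K_0(\tau,p,p)\big)\frac{d\tau}{\tau^{1+1/q}}.
$$
This proves the expansion, with
\begin{equation}\label{eq.a4}
  a_4=\frac\kappa4\sum_{p\in\cP}J_p.
\end{equation}

It remains to determine the sign. The integrand of each $J_p$ is non-negative, by the bound (c) of Section \ref{sec.heat}. A smooth conic has no inflection points, so its curvature is everywhere strictly negative. If $p$ lies on the conic, then
$$
  1-4\pi\tau K_0(\tau,p,p)=-\tfrac\tau6\scal(p)+O(\tau^2)
$$
is positive for small $\tau$. Hence $J_p>0$ and $a_4>0$. \qed

\begin{remark}
The same proof applies to any polynomial $P$ satisfying the conditions of Section \ref{sec.curves}, provided that $C_0$ has non-zero curvature at some point of $\cP$. If $P$ has degree $k$, the surface is $z^{kq}P(\xi/z^q)=z^{kq+1}$. The lower bound on $q$ comes only from the exponents in Lemma \ref{lem.stab}, which we have not tried to optimize.
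\end{remark}

\section{Zeta functions and Lie structures at infinity}\label{sec.cons}

We conclude with the consequences of Theorems \ref{thm.two} and \ref{thm.main} announced in the Introduction.

\subsection{The zeta function}
We recall that, for $\Re s>n$,
$$
  \Gamma(s)\zeta(s)=\int_0^\infty t^{s-1}\big(\Tr e^{-t\Delta}-\dim\ker\Delta\big)\,dt.
$$

\begin{corollary}\label{cor.zeta}
\emph{(i)} For each irreducible projective variety of dimension $n$ there is $\delta>0$ such that $\zeta$ is meromorphic for $\Re s>n-1-\delta$, with at most simple poles at $n$ and $n-1$. The spectrum of a normal variety determines its dimension, its degree, and its sectional genus.

\emph{(ii)} For each $n\ge2$ and each $q\ge2000$ there is a normal projective variety of dimension $n$ whose zeta function is meromorphic for $\Re s>s_0:=n-1-1/q$ and satisfies
$$
  \Gamma(s)\zeta(s)=\frac{B_0}{s-s_0}+B_1\log\frac1{s-s_0}+O(1),\qquad s\downarrow s_0,
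$$
with $B_1>0$. This zeta function has no meromorphic continuation to a neighborhood of $s_0$, and the heat trace has no classical expansion.
\end{corollary}

\begin{proof}
Part (i) follows from Theorem \ref{thm.two}. For (ii), take a surface $X$ as in Theorem \ref{thm.main} and the Segre embedding of $X\times\PP^{n-2}$. The induced metric is the product metric. So the heat trace is that of $X$ multiplied by $c\,t^{2-n}(1+O(t))$, with $c>0$. As $\sigma=s-s_0\downarrow0$ we have
$$
  \int_0^{1/2}\frac{t^{\sigma-1}\,dt}{\log(1/t)}=\log\frac1\sigma+O(1),
  \qquad
  \int_0^{1/2}\frac{t^{\sigma-1}\,dt}{\log^{3/2}(1/t)}=O(1).
$$
This gives the stated behavior at $s_0$, which no meromorphic function has. A classical expansion would continue $\Gamma(s)\zeta(s)$ meromorphically to $\CC$.
\end{proof}

\subsection{Melrose's program}
Let $M$ be a compact manifold with corners, and let $\VV_b$ be the Lie algebra of the vector fields tangent to its faces. A \emph{Lie structure at infinity} on the interior of $M$ is a Lie subalgebra $\VV\subset\VV_b$ that is a finitely generated projective $C^\infty(M)$-module and that imposes no condition in the interior \cite{ALN}. Thus $\VV$ is the space of sections of a vector bundle on $M$ extending the tangent bundle of the interior. A metric on the interior is \emph{compatible} if it comes from a metric on this bundle. The following observation is elementary.

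\begin{proposition}\label{prop.Lie}
For every projective variety $X$ there are a Lie structure at infinity $(M,\VV)$ on $X_0$ and a product $\lambda$ of powers of boundary defining functions such that $\lambda^{-2}g$ is compatible. The operator $\lambda^2\Delta$ is an elliptic element of the algebra generated by $\VV$ and $C^\infty(M)$.
\end{proposition}

\begin{proof}
We choose the resolution $Y$ of Section \ref{sec.two} so that $Y\smallsetminus X_0$ is a divisor with simple normal crossings. Let $M$ be the real blow-up of $Y$ along its components, and let $r$ be the product of the boundary defining functions. Let $\mathcal W$ be the module of smooth sections over $M$ of the pull-back of $\hat T$. The differential of $M\to\PP^N$ gives $\VV_b\subset\mathcal W$. Local holomorphic frames of $\hat T$ consist of meromorphic vector fields on $Y$, so $r^k\mathcal W\subset\VV_b$ for some $k$. Hence $[\mathcal W,\mathcal W]\subset r^{-2k}\mathcal W$. It follows that $\VV:=r^{2k}\mathcal W$ is closed under brackets, and we take $\lambda=r^{2k}$.

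The operator $\lambda^2\Delta$ differs from the Laplacian of the compatible metric $\lambda^{-2}g$ by a constant multiple of the gradient of $\log\lambda$ in that metric. This gradient belongs to $\VV$.
\end{proof}

The calculus of \cite{ALN} is thus available on every variety. Corollary \ref{cor.zeta} shows that the subsequent construction of a polyhomogeneous heat kernel is in general impossible. Indeed, suppose that $X_0\times(0,1)$ is the interior of a compact manifold with corners on which $\sqrt t$ extends to a b-fibration onto $[0,1]$, and on which the density $K_{X_0}(t,x,x)\,dV\,dt$ is polyhomogeneous. Melrose's push-forward theorem \cite{push} would then give a classical expansion of the trace. For the surfaces of Theorem \ref{thm.main}, no such compactification exists.

\begin{remark}
The new term in Theorem \ref{thm.main} is a continuous superposition of real powers of $t$, since $t^\alpha/\log(1/t)=\int_\alpha^\infty t^a\,da$. We do not know whether every heat trace can be described to all orders by such superpositions. In particular, we do not know whether $\zeta$ always extends holomorphically to $\CC\smallsetminus(-\infty,n]$.
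\end{remark}

\end{document}
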